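\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The mean value of the Erd\H os--Hooley Delta function]{A short proof of an upper bound on the mean value of the Erd\H os--Hooley Delta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11N37; Secondary: 11N25, 11N64}
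\keywords{Erd\H os--Hooley Delta function, concentration of divisors, exponential moments}

\begin{abstract}
Let $\Delta(n)$ be the largest number of divisors of $n$ in an interval $(e^u,e^{u+1}]$. We give a short, self-contained proof that $\sum_{n\le x}\Delta(n)\ll x(\log\log x)^2$ for $x\ge100$. This contains the theorem of Koukoulopoulos--Tao, which has the exponent $11/4$, and its refinement by La Bret\`eche--Tenenbaum, which has the exponent $5/2$.
\end{abstract}

\maketitle

\section{Introduction}

The clustering of the divisors of a natural number $n$ is measured by the \emph{Erd\H os--Hooley Delta function}
\[
\Delta(n)\coloneqq\max_{u\in\R}\Delta(n;u),
\qquad\text{where}\quad
\Delta(n;u)\coloneqq\#\{d|n: e^u<d\le e^{u+1}\}.
\]
It originates in a problem of Erd\H os \cite{erdos}. Hooley \cite{hooley} found that bounds on its mean value have Diophantine applications, and showed that
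\[
\sum_{n\le x}\Delta(n)\ll x(\Log x)^{4/\pi-1}
\]
for $x\ge1$. Throughout, we write
\[
\Log x\coloneqq\max\{1,\log x\},\qquad
\Log_2x\coloneqq\Log(\Log x),\qquad
\Log_3x\coloneqq\Log(\Log_2x).
\]

The work of Hall and Tenenbaum in the 1980s (see \cite{HT1,Ten,HT3} and the book \cite{HT-book}) led to the estimates
\begin{equation}\label{eq:HT}
x\Log_2x\ll\sum_{n\le x}\Delta(n)\ll x\exp\Big(c\sqrt{\Log_2x\Log_3x}\,\Big)
\end{equation}
for some constant $c$, and La Bret\`eche and Tenenbaum \cite{BT1} later removed the triple logarithm. The first upper bound by a power of $\Log_2x$ is the theorem of Koukoulopoulos and Tao \cite{KT} that
\begin{equation}\label{eq:KT}
\sum_{n\le x}\Delta(n)\ll x(\Log_2x)^{11/4}.
\end{equation}
By adding a Fourier-analytic step to their argument, La Bret\`eche and Tenenbaum \cite{BT2} lowered the exponent to $5/2$. To our knowledge, this is the best upper bound in the literature; see also \cite{BT3}. In the other direction, Ford, Koukoulopoulos and Tao \cite{FKT} showed that the exponent cannot be smaller than $1.3533\dots$.

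The purpose of this note is to give a much simpler proof of \eqref{eq:KT}. It turns out to yield a better exponent as well.

\begin{theorem}[Mean value bound]\label{main}
Uniformly for $x\ge1$,
\[
\sum_{n\le x}\Delta(n)\ll x(\Log_2x)^2.
\]
\end{theorem}

\begin{rem}
The proof in \cite{KT} combines a sharp large deviation estimate for the divisor function, the Brun--Titchmarsh inequality, an induction on moments over a nested family of sets of integers, and a dyadic summation of weak type bounds. None of these steps occurs here. Their place is taken by one inequality, valid for every $n$ (Proposition \ref{key}). The only facts about primes that we use are Chebyshev's upper bound and the Euler product for $\zeta(s)$ with real $s>1$.
\end{rem}

\section{Notation}

The notation $X\ll Y$, or $Y\gg X$, means that $|X|\le CY$ for an absolute constant $C$, and $X\asymp Y$ means that $X\ll Y\ll X$. The letter $p$ is reserved for primes. We let $\tau(n)$ be the number of divisors of $n$ and $\CS$ the set of square-free natural numbers, and we put $z_+\coloneqq\max\{z,0\}$.

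\section{Methods of proof}

This section explains the idea and its sources. Of its contents, only the identity
\begin{equation}\label{eq:split}
\Delta(np;u)=\Delta(n;u)+\Delta(n;u-\log p)\qquad(p\nmid n)
\end{equation}
is used later. It follows on sorting the divisors of $np$ according to whether they are multiples of $p$.

Since the work of Maier and Tenenbaum \cite{MT} and of Tenenbaum \cite{Ten}, this identity has been exploited through the moments $M_q(n)\coloneqq\int_\R\Delta(n;u)^q\dee u$. The points $\log p$, weighted by $(\log p)/p$, resemble Lebesgue measure on a half-line. So \eqref{eq:split} suggests a recursion of the rough shape
\begin{equation}\label{eq:heuristic}
\sum_{p\nmid n}\frac{\log p}{p}\big(M_q(np)-2M_q(n)\big)\lessapprox\sum_{a=1}^{q-1}\binom qa M_a(n)M_{q-a}(n).
\end{equation}
An insight of \cite{KT}, and our starting point, is that the convolution on the right should be kept intact, because it is compatible with bounds of the form $M_q(n)/\tau(n)\lessapprox q!A^{q-1}$. In that paper $A$ is fixed, and such bounds are proved for one $q$ after another, with some integers discarded at each step.

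We make two changes. First, we treat all $q$ at once: on the level of exponential generating functions, the right side of \eqref{eq:heuristic} is simply a square. Second, we let $A$ depend on $n$, defining $A(n)$ essentially by the equation
\[
\sum_{q\ge2}\frac{M_q(n)/\tau(n)}{q!\,A(n)^{q-1}}=1.
\]
This prescribes the value of the generating function, and hence of its square. No integer needs to be discarded, and the quadratic recursion \eqref{eq:heuristic} becomes the linear estimate
\[
\sum_{p\nmid n}\frac{\log p}{p}\big(A(np)-A(n)\big)_+\ll\tau(n).
\]
It follows quickly that $A(n)$ is $\ll\Log_2x$ on average. Passing from $A(n)$ to $\Delta(n)$ costs a second factor of $\Log_2x$. To avoid primes in short intervals, we run the argument with a local maximum of $\Delta(n;u)$ in place of $\Delta(n;u)$ itself.

The definition of $A(n)$ is modelled on the Luxemburg norm of an exponential Orlicz space, and the local maximum is the one familiar from Wiener amalgam norms. The averaging over $n$ is done with a differential inequality for a Dirichlet series, a device that we take from the work of Hall and Tenenbaum on $\Delta$ (see \cite{Ten,HT3,HT-book}).

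\section{Basic estimates}

Chebyshev's bound states that
\begin{equation}\label{eq:cheb}
\sum_{p\le y}\log p\ll y\qquad(y>0).
\end{equation}
Taking $y=e^{v+1}$, we see that
\begin{equation}\label{eq:cheb2}
\sum_{|\log p-v|\le1}\frac{\log p}{p}\ll1\qquad(v\in\R).
\end{equation}
For $1<s\le2$, we also have the elementary relations
\begin{equation}\label{eq:zeta}
\zeta(s)\le\frac2{s-1},\qquad
\sum_{n\ge1}\frac{\tau(n)}{n^s}=\zeta(s)^2,\qquad
\sum_p\frac{\log p}{p^s}\le-\frac{\zeta'(s)}{\zeta(s)}.
\end{equation}

Every divisor of $ab$ is a divisor of $a$ times a divisor of $b$. Hence $\Delta(ab;u)\le\sum_{d|a}\Delta(b;u-\log d)$, and so
\begin{equation}\label{eq:submult}
\Delta(ab)\le\tau(a)\Delta(b)\qquad(a,b\in\N).
\end{equation}
This gives the following standard reduction (compare \cite[Theorem 61]{HT-book}).

\begin{lemma}[Logarithmic weights]\label{weights}
For $x\ge1$,
\[
\sum_{\substack{n\in\CS\\ n\le x}}\Delta(n)\ll\frac{x}{\Log x}\sum_{\substack{n\in\CS\\ n\le x}}\frac{\Delta(n)}{n}.
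\]
\end{lemma}

\begin{proof}
If $m\le x$ is square-free, then $\Log x\le1+\log(x/m)+\log m\le x/m+\sum_{p|m}\log p$. Multiply by $\Delta(m)$ and sum over $m$. Writing $m=np$ in the last term and using $\Delta(np)\le2\Delta(n)$, we get
\[
(\Log x)\sum_{\substack{m\in\CS\\ m\le x}}\Delta(m)
\le x\sum_{\substack{m\in\CS\\ m\le x}}\frac{\Delta(m)}m
+2\sum_{\substack{n\in\CS\\ n\le x}}\Delta(n)\sum_{p\le x/n}\log p.
\]
Now apply \eqref{eq:cheb}.
\end{proof}

\section{Control on the Delta function}

For $n\in\N$, put
\[
f_n(u)\coloneqq\max_{u\le v\le u+1}\Delta(n;v).
\]
This is a non-negative step function of compact support, with maximum $\Delta(n)$. It is at most the number of divisors of $n$ in $(e^u,e^{u+2}]$, so
\begin{equation}\label{eq:f-mass}
\int_\R f_n(u)\dee u\le2\tau(n).
\end{equation}

Let $\Psi(z)\coloneqq e^z-1-z$, and for $t>0$ set
\begin{equation}\label{eq:E}
E_n(t)\coloneqq\frac{t^2}{\tau(n)}\int_\R\Psi\Big(\frac{f_n(u)}t\Big)\dee u
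=\frac1{\tau(n)}\sum_{q\ge2}\frac{t^{2-q}}{q!}\int_\R f_n(u)^q\dee u.
\end{equation}
The function $E_n$ is positive and continuous, and the series shows that it is decreasing. It therefore has a unique fixed point, which we call $A(n)$:
\[
E_n(A(n))=A(n).
\]
If $A(n)>t$, then $A(n)=E_n(A(n))\le E_n(t)$. Thus
\begin{equation}\label{eq:test}
A(n)\le\max\{t,E_n(t)\}\qquad\text{for every}\ t>0.
\end{equation}
For instance, \eqref{eq:f-mass} and the bound $\Psi(z)\le z$ on $[0,1]$ give $E_n(\tau(n))\le2\tau(n)$, whence
\begin{equation}\label{eq:crude}
A(n)\le2\tau(n).
\end{equation}

The fixed point equation will be used through the function
\[
g_n(u)\coloneqq A(n)\big(e^{f_n(u)/A(n)}-1\big)\ge0.
\]

\begin{lemma}[Mass and regularity]\label{mass}
For all $n\in\N$ and $u\in\R$,
\[
\int_\R g_n(w)\dee w\le3\tau(n)
\qquad\text{and}\qquad
g_n(u)\le\int_{u-1}^{u+1}g_n(w)\dee w.
\]
\end{lemma}

\begin{proof}
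With $A=A(n)$, we have $g_n=f_n+A\Psi(f_n/A)$. The integral of the second summand is $\tau(n)E_n(A)/A=\tau(n)$, so the first claim follows from \eqref{eq:f-mass}.

For the second, choose $v\in[u,u+1]$ with $f_n(u)=\Delta(n;v)$. If $w\in[v-1,v]$, then $v\in[w,w+1]$, so $f_n(w)\ge f_n(u)$ and hence $g_n(w)\ge g_n(u)$. Integrate this over $[v-1,v]\subseteq[u-1,u+1]$.
\end{proof}

\begin{corollary}[Pointwise bound]\label{pointwise}
For all $n\in\N$ and $T\ge1$,
\[
\Delta(n)\le A(n)\log T+\frac{3\tau(n)}T.
\]
\end{corollary}

\begin{proof}
Lemma \ref{mass} shows that $g_n(u)\le3\tau(n)$ for all $u$. At a point where $f_n(u)=\Delta(n)$, this says that
\[
\Delta(n)\le A(n)\log\Big(1+\frac{3\tau(n)}{A(n)}\Big).
\]
It remains to note that $\log(1+z)\le\log(T+z)\le\log T+z/T$ for $z\ge0$.
\end{proof}

\section{The key increment estimate}

\begin{proposition}[Key increment estimate]\label{key}
There is an absolute constant $C$ such that, for every $n\in\N$,
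\[
\sum_{p\nmid n}\frac{\log p}{p}\big(A(np)-A(n)\big)_+\le C\tau(n).
\]
\end{proposition}

\begin{proof}
Write $A=A(n)$ and let $p\nmid n$. Then $\tau(np)=2\tau(n)$, and taking maxima in \eqref{eq:split} gives
\[
f_{np}(u)\le f_n(u)+f_n(u-\log p).
\]
The function $\Psi$ is increasing on $[0,\infty)$ and satisfies
\[
\Psi(a+b)=\Psi(a)+\Psi(b)+(e^a-1)(e^b-1).
\]
We take $a=f_n(u)/A$ and $b=f_n(u-\log p)/A$, multiply by $A^2/(2\tau(n))$, and integrate over $u$. Each of $\Psi(a)$ and $\Psi(b)$ contributes $E_n(A)/2=A/2$, so
\[
E_{np}(A)\le A+\frac1{2\tau(n)}\int_\R g_n(u)g_n(u-\log p)\dee u.
\]
By \eqref{eq:test}, applied to $np$ with $t=A$, it follows that
\begin{equation}\label{eq:increment}
\big(A(np)-A(n)\big)_+\le\frac1{2\tau(n)}\int_\R g_n(u)g_n(u-\log p)\dee u.
\end{equation}
Next, Lemma \ref{mass} and \eqref{eq:cheb2} show that, uniformly in $u$,
\[
\sum_p\frac{\log p}p\,g_n(u-\log p)
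\le\int_\R g_n(w)\sum_{|\log p-(u-w)|\le1}\frac{\log p}p\dee w\ll\tau(n).
\]
Summing \eqref{eq:increment} with the weights $(\log p)/p$, we therefore obtain
\[
\sum_{p\nmid n}\frac{\log p}{p}\big(A(np)-A(n)\big)_+\ll\int_\R g_n(u)\dee u\le3\tau(n).\qedhere
\]
\end{proof}

\section{Closing the argument}

\begin{corollary}[Average of $A$]\label{average}
Let $x\ge1$ and $\sigma\coloneqq1+1/\Log x$. Then
\[
\sum_{n\in\CS}\frac{A(n)}{n^\sigma}\ll(\Log x)\Log_2x.
\]
\end{corollary}

\begin{proof}
By \eqref{eq:crude}, the Dirichlet series $D(s)\coloneqq\sum_{m\in\CS}A(m)m^{-s}$ converges for $s>1$, and so may be differentiated term by term there. Let $1<s\le2$. We use $\log m=\sum_{p|m}\log p$ for $m\in\CS$ and write $m=np$. Proposition \ref{key} and \eqref{eq:zeta} then give
\begin{align*}
-D'(s)&=\sum_{n\in\CS}\frac1{n^s}\sum_{p\nmid n}\frac{\log p}{p^s}A(np)\\
&\le\sum_{n\in\CS}\frac1{n^s}\bigg(A(n)\sum_p\frac{\log p}{p^s}+\sum_{p\nmid n}\frac{\log p}{p}\big(A(np)-A(n)\big)_+\bigg)\\
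&\le-\frac{\zeta'(s)}{\zeta(s)}D(s)+C\zeta(s)^2.
\end{align*}
After division by $\zeta(s)$, this reads
\[
-\Big(\frac D\zeta\Big)'(s)\le C\zeta(s)\le\frac{2C}{s-1}.
\]
Integrating over $[\sigma,2]$, we find that
\[
\frac{D(\sigma)}{\zeta(\sigma)}\le\frac{D(2)}{\zeta(2)}+2C\log(\Log x)\ll\Log_2x.
\]
Since $\zeta(\sigma)\le2\Log x$, the corollary follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
With $\sigma$ as above, we have $1/n\le e/n^\sigma$ for $n\le x$. Hence Corollary \ref{pointwise} with $T=\Log x$, followed by Corollary \ref{average} and \eqref{eq:zeta}, yields
\[
\sum_{\substack{n\in\CS\\ n\le x}}\frac{\Delta(n)}n
\ll(\Log_2x)\sum_{n\in\CS}\frac{A(n)}{n^\sigma}+\frac{\zeta(\sigma)^2}{\Log x}
\ll(\Log x)(\Log_2x)^2.
\]
By Lemma \ref{weights}, the sum of $\Delta(n)$ over square-free $n\le x$ is thus $\ll x(\Log_2x)^2$, for every $x\ge1$. Finally, each natural number can be written as $a^2m$ with $m\in\CS$, so \eqref{eq:submult} gives
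\[
\sum_{n\le x}\Delta(n)\le\sum_{a\le\sqrt x}\tau(a^2)\sum_{\substack{m\in\CS\\ m\le x/a^2}}\Delta(m)
\ll x(\Log_2x)^2\sum_{a\ge1}\frac{\tau(a^2)}{a^2}\ll x(\Log_2x)^2.\qedhere
\]
\end{proof}

\begin{rem}
Corollary \ref{average} is sharp, as one sees from the Fourier argument of Hall and Tenenbaum behind the lower bound in \eqref{eq:HT}. Indeed, the term $q=2$ of \eqref{eq:E} and Plancherel's theorem show that, for $n\in\CS$,
\[
A(n)\ge\frac{M_2(n)}{2\tau(n)}\gg\int_0^1\prod_{p|n}\big(1+\cos(\theta\log p)\big)\dee\theta,
\]
and therefore $D(\sigma)\gg\zeta(\sigma)\int_0^1|\zeta(\sigma+i\theta)|\dee\theta\asymp(\Log x)\Log_2x$. So if the exponent $2$ in Theorem \ref{main} is not optimal, the loss lies in Corollary \ref{pointwise} and not in the average of $A$.
\end{rem}

\end{document}
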